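\documentclass[english]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\title{The congruence subgroup problem for $\mathrm{SU}(2,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ball}{\mathbb{B}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\gP}{\mathfrak{P}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\To}{\longrightarrow}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
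\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fr}{Fr}
\newcommand{\cts}{\mathrm{cts}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\begin{abstract}
We show that every arithmetic lattice in $\SU(2,1)$ has infinite congruence
kernel, as Serre conjectured. The new cases are the lattices defined by
division algebras, such as the fundamental groups of fake projective planes.
The result extends to $\SU(n-1,1)$ when the local invariants of the algebra
are $0$ or $\pm1/n$. We obtain non-congruence subgroups by transferring theta
series modulo $l$ between inner forms.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simply connected, absolutely almost simple group over a number
field $F$, and let $\Gamma\subset G(F)$ be a congruence subgroup. The
profinite and congruence completions of $\Gamma$ fit into an exact sequence
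\[1\To C(G)\To\widehat{\Gamma}\To\overline{\Gamma}\To1,\]
and the \emph{congruence kernel} $C(G)$ does not depend on $\Gamma$. Serre
(\cite{ser70}) conjectured that $C(G)$ is finite if $G(F\otimes\R)$ has rank at
least two, and infinite if it has rank one; see \cite{pr08} for a survey. In
rank one, the usual way to prove that $C(G)$ is infinite is to find a subgroup
of finite index in $\Gamma$ with infinite abelianisation.

The arithmetic lattices in $\SU(n-1,1)$, $n\geq3$, come from central simple
algebras of degree $n$ over CM fields. For matrix algebras, congruence
subgroups with infinite abelianisation were constructed from theta series by
Kazhdan (\cite{kaz77}) and Wallach (\cite{wal84}). If the algebra is a division
algebra at some finite place, then there are no such congruence subgroups, by
theorems of Rogawski (\cite{rog90}, for $n=3$) and Clozel (\cite{clo93}). The
best known examples of this second kind are the fundamental groups of fake
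projective planes (\cite{kli03}, \cite{py07}). To our knowledge, Serre's
conjecture has not been decided for any lattice of the second kind.

We prove it for all such lattices in $\SU(2,1)$, and for infinitely many
commensurability classes in each higher dimension, by constructing torsion
classes. Theta series do not transfer to a division algebra in characteristic
zero. We show that they do transfer modulo $l$, provided that they satisfy a
level raising congruence at each ramified place, and this congruence can be
arranged by varying a Hecke character. We add the ramified places one at a
time, passing alternately from a definite unitary group to a ball quotient by
$p$-adic uniformisation, and from a ball quotient to a definite group by
restriction to supersingular points.

This alternation is modelled on the work of Ribet (\cite{rib90}) and
Bertolini--Darmon (\cite{bd05}) on Shimura curves. The link between the
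splitting of supersingular points in a cover and its Hecke invariance is due,
for curves, to Ihara (\cite{iha75}), and CM points were used to study abelian
covers of modular curves by Vatsal (\cite{vat05}). Torsion in the cohomology of
the ball quotients considered here has been studied by Boyer (\cite{boy18}).
Our argument does not treat local invariants other than $0$ and $\pm1/n$, which
can occur when $n\geq4$, and it does not produce subgroups with infinite
abelianisation.

\section{Statement of the main results}

Fix an integer $n\geq3$, a totally real field $F$ with a real place $\tau$, and
a totally imaginary quadratic extension $E/F$. Write $\A$ for the finite adeles
of $F$, and $\A^\p$ for those away from a finite place $\p$. The ring of
integers of $F_\p$ is $\bigO_\p$. When the place is clear, $\varpi$ is a
uniformiser, $q$ is the order of the residue field and $p$ is its
characteristic.

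Let $B$ be a central simple $E$-algebra of degree $n$, with an involution $*$
inducing complex conjugation on $E$, and let $G=\SU(B,*)$. We call $G$
\emph{definite} if it is compact at every real place, and \emph{hyperbolic} if
$G(F_\tau)\simeq\SU(n-1,1)$ and it is compact at the other real places. Only
these two kinds of group will occur. We say that $G$ is of \emph{Drinfeld type}
if every local invariant of $B$ is $0$ or $\pm1/n$. Recall that $B$ can only
ramify above places of $F$ which split in $E$, and that its invariants at
conjugate places are opposite.

\begin{thm}\label{main}
Let $G$ be hyperbolic and of Drinfeld type. Then for all but finitely many
primes $l$, the space $\Hom_\cts(C(G),\F_l)$ is infinite-dimensional. In
particular, $C(G)$ is infinite.
\end{thm}

Every arithmetic lattice in $\SU(n-1,1)$ comes from a hyperbolic group, and if
$n=3$ then every group is of Drinfeld type. So we have:

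\begin{cor}
Every arithmetic lattice in $\SU(2,1)$ has infinite congruence kernel. In
particular, this holds for the lattices which uniformise fake projective
planes.
\end{cor}

The proof is an induction, for which we need a more precise statement. If $G$
is definite, let $\cH(G)$ be the space of locally constant functions
$G(F)\backslash G(\A)\to\F_l$. If $G$ is hyperbolic, let $\ball$ be the complex
ball of dimension $n-1$. For a sufficiently small compact open subgroup
$K\subset G(\A)$ put $X_K=(G(F)\cap K)\backslash\ball$, and let
\[\cH(G)=\varinjlim_K H^1(X_K,\F_l)=\Hom_\cts(C(G),\F_l).\]
The second equality holds because $C(G)$ is the intersection of the profinite
completions of the congruence subgroups. In both cases $\cH(G)$ is a smooth
representation of $G(\A)$.

We call a finite place $\p$ of $F$ \emph{split} if it splits in $E$ and $B$ is
unramified above it. For each of the two places $\gP|\p$, the simple
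$B_\gP$-module $W$ has dimension $n$ over $F_\p$, and $G(F_\p)=\SL(W)$. The two
modules are dual to each other, and an \emph{orientation} of $\p$ is a choice
of one of them.

Let $S$ be a finite set of split places with orientations $W_\p$, let
$\nu=(\nu_\p)\in(\F_l^\times)^S$, and let $M$ be a smooth $\F_l$-representation
of $\prod_{\p\in S}\SL(W_\p)$. A \emph{harmonic system} of type $(S,\nu)$ in
$M$ is an equivariant map $\xi$ from the set of tuples of lattices
$(L_\p\subset W_\p)_{\p\in S}$ to $M$ which satisfies, in each variable,
\begin{align}
\sum_{L\subsetneq L'\subsetneq L''}\xi(L')&=q\,\xi(L)+\xi(L'')
\quad\text{whenever }L''/L\simeq(\bigO_\p/\varpi)^2,\tag{H1}\\
\xi(\varpi^{-1}L)&=\nu_\p\,\xi(L).\tag{H2}
\end{align}
We say that $\nu_\p$ is \emph{generic} if $\nu_\p\neq1,q^n$. Theorem
\ref{main} will be deduced from the following result.

\begin{thm}\label{systems}
Let $G$ be hyperbolic and of Drinfeld type, and let $\rr$ be an oriented split
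place. For all but finitely many primes $l$, and for every generic
$\nu_\rr\in\F_l^\times$, there is a non-zero harmonic system of type
$(\{\rr\},\nu_\rr)$ in $\cH(G)$.
\end{thm}

\section{Transfer theorems}

Only finitely many places will be named in the proof, and they do not depend on
$l$. We assume from now on that $l\nmid\#\GL_n(\F_q)$ at each of them. Thus
$l\nmid p(q^n-1)$, and $l$ is prime to the pro-order of $\SL_n(\bigO_\p)$.
Cohomology has coefficients in $\F_l$ unless others are shown. We need two
elementary lemmas on harmonic systems. Write $\cS(W,\Z)$ for the locally
constant, compactly supported functions $W\to\Z$.

\begin{lemma}\label{schwartz}
The map $L\mapsto1_L$ identifies the free abelian group on the lattices in
$W$, modulo the relations {\rm(H1)}, with $\cS(W,\Z)^{\bigO_\p^\times}$.
\end{lemma}

\begin{proof}
The functions $1_L$ satisfy (H1). Fix a lattice $L_1$. If $L''\supset L_1$ and
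$L''/L_1$ is not cyclic, then it has a quotient $(\bigO_\p/\varpi)^2$, and (H1)
expresses $L''$ in terms of smaller lattices containing $L_1$. So the lattices
$L$ with $L/L_1$ cyclic generate all those containing $L_1$. Cyclic submodules
of $W/L_1$ correspond to $\bigO_\p^\times$-orbits, by taking generators, and
their characteristic functions are related to those of the orbits by a
unitriangular matrix. They therefore form a basis for the invariant functions
of finite support on $W/L_1$. Now let $L_1$ shrink.
\end{proof}

\begin{lemma}\label{constants}
Suppose that $\nu_\rr$ is generic for some $\rr\in S$. Let $M_0\subset M$ be a
subrepresentation on which $\SL(W_\rr)$ acts trivially. Then every harmonic
system of type $(S,\nu)$ in $M_0$ is zero, and every harmonic system of type
$(S,\nu)$ in $M/M_0$ lifts uniquely to one in $M$.
\end{lemma}

\begin{proof}
Suppose first that $S=\{\rr\}$. The orbits of $\SL(W_\rr)$ on lattices are
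indexed by the volume $q^m$, so an equivariant map to $M_0$ is a sequence
$c=(c_m)_{m\in\Z}$. If $\sigma$ is the shift, then (H1) and (H2) say that
$Pc=Qc=0$, where $P=(\sigma-1)(\sigma-q)$ and $Q=\sigma^n-\nu_\rr$. As
$\nu_\rr$ is generic we can write $1=P'P+Q'Q$ in $\F_l[\sigma]$, so $c=0$.

A system in $M/M_0$ lifts to an equivariant map $\xi$ with values in $M$,
because the stabilisers of lattices have pro-order prime to $l$. For $L$ of
volume $q^m$, the elements
\[e_m=q\xi(L)+\xi(L'')-\sum\xi(L'),\qquad
d_m=\xi(\varpi^{-1}L)-\nu_\rr\xi(L)\]
lie in $M_0$ and depend only on $m$, and $Qe=Pd$. Then $c=P'e+Q'd$ satisfies
$Pc=e$ and $Qc=d$, so $\xi-c$ is harmonic. It is the only harmonic lift, by the
previous paragraph.

In general, apply this with the other variables fixed. By uniqueness, the lifts
are equivariant and harmonic in the other variables too.
\end{proof}

The induction starts from theta series.

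\begin{lemma}\label{theta}
Suppose that $B$ is a matrix algebra, and let $S$ be a finite set of oriented
split places. For all but finitely many $l$, and for every
$\nu\in(\F_l^\times)^S$, there is a non-zero harmonic system of type $(S,\nu)$
in $\cH(G)$.
\end{lemma}

\begin{proof}
Here $G$ is the special unitary group of a Hermitian space of dimension $n$.
Let $\cH(G,\C)$ be the space of locally constant complex functions on
$G(F)\backslash G(\A)$ if $G$ is definite, and $\varinjlim H^1(X_K,\C)$ if $G$
is hyperbolic. Let $U$ be the norm one torus of $E/F$, and let $\omega$ be a
Weil representation of $G(\A)\times U(\A)$. We use the following standard fact.
For a suitable $\omega$ there is a character $\chi$ of $U(\A)$ such that, for
every finite order character $\eta$ of $U(F)\backslash U(\A)$, there is a
non-zero $G(\A)$-equivariant map
\[\theta:\omega\To\cH(G,\C)\quad\text{with}\quad
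\theta\circ\omega(z)=\chi\eta(z)\,\theta\quad(z\in U(\A)).\]
The map is the theta lift from $U$. At the compact real places one takes the
vacuum vector, and at $\tau$, in the hyperbolic case, the vectors which give
holomorphic $1$-forms. As $n\geq3$, the Rallis inner product formula expresses
the norm of the lift as an absolutely convergent product of local integrals,
and each of these can be made non-zero because the Hermitian space is isotropic
at every finite place. See \cite{li92}, and for the hyperbolic case also
Proposition 4.13 of \cite{liu21}.

For $\p\in S$ we may realise $\omega_\p$ on $\cS(W_\p,\Z)\otimes\C$, with
$\SL(W_\p)$ acting linearly, and with $U(F_\p)=F_\p^\times$ acting by
dilations twisted by a character. So dilation by $a\in F_\p^\times$ multiplies
$\theta$ by $\psi_\p\eta_\p(a)$, for a smooth character $\psi_\p$ which does not
depend on $\eta$. The $\eta_\p$, $\p\in S$, can be arbitrary characters of
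finite order. Indeed, by the Grunwald--Wang theorem there is a finite order
Hecke character of $E$ with a prescribed component at one place above each $\p$
and trivial component at the other, and we restrict it to $U$.

For all but finitely many $l$ there is an isomorphism
$\C\simeq\overline{\Q}_l$ under which each $\psi_\p(\varpi)$ is a unit. Every
element of $\overline{\F}_l^\times$ lifts to a root of unity. We can therefore
choose $\eta$ so that $\theta$ is invariant under each $\bigO_\p^\times$, and so
that the dilation taking $1_L$ to $1_{\varpi^{-1}L}$ multiplies $\theta$ by a
unit $\widetilde{\nu}_\p$ lifting $\nu_\p$. By Lemma \ref{schwartz}, there is a
vector $\phi^S$ away from $S$ such that
\[\xi((L_\p))=\theta\Bigl(\bigotimes_{\p\in S}1_{L_\p}\otimes\phi^S\Bigr)\]
is not identically zero. It is equivariant, and it satisfies (H1), and (H2)
with $\widetilde{\nu}$ in place of $\nu$.

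In the definite case, the values of $\xi$ are $\overline{\Q}_l$-valued
functions on a compact set. In the hyperbolic case they are homomorphisms from
congruence subgroups to $\overline{\Q}_l$, which we extend to the profinite
completions and restrict to $C(G)$. This restriction is injective, since a
compact open subgroup of $G(\A)$ has no non-zero continuous homomorphism to
$\overline{\Q}_l$. In both cases the supremum norm is $G(\A)$-invariant, and it
takes finitely many values on the image of $\xi$, by equivariance and (H2).
Scale $\xi$ so that the largest is $1$, reduce modulo the maximal ideal, and
compose with a suitable $\F_l$-linear map $\overline{\F}_l\to\F_l$.
\end{proof}

We next pass from definite groups to hyperbolic groups. Suppose that $G$ is
hyperbolic, and that $B$ has invariants $\pm1/n$ above $\p$, so that $G(F_\p)$
is compact. Let $G'$ be the definite inner form of $G$ for which $\p$ is split
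and $G'(\A^\p)=G(\A^\p)$. We use the uniformisation theorem of Rapoport--Zink
(\cite{rz96}) and Varshavsky (\cite{var98}), restricted to a connected
component. It gives an orientation $W$ of $\p$ for $G'$, an isomorphism
$\C\simeq\C_p$, and isomorphisms of rigid spaces
\begin{equation}\label{unif}
X_{G(F_\p)K}^{\mathrm{an}}\simeq\Gamma_K\backslash\Omega,\qquad
\Gamma_K=G'(F)\cap K,
\end{equation}
for small compact open $K\subset G(\A^\p)$, compatible with the action of
$G(\A^\p)$ on the two towers. Here $\Omega$ is Drinfeld's space, the complement
of the rational hyperplanes in the projective space whose linear forms are $W$.

\begin{thm}\label{up}
In this situation, suppose that $\cH(G')$ contains a non-zero harmonic system
of type $(S,\nu)$, where $\p\in S$ is oriented by $W$, $\nu_\p=1$, and
$\nu_\rr$ is generic for some $\rr\in S$. Then $\cH(G)$ contains a non-zero
harmonic system of type $(S\setminus\{\p\},\nu)$.
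\end{thm}

\begin{proof}
Let $\xi$ be the given system, and fix the lattices away from $\p$. By Lemma
\ref{schwartz}, $\xi$ is a linear map on $\cS(W,\Z)^{\bigO_\p^\times}$, and it is
invariant under dilation by $\varpi$. Given a compact open
$D\subset\PP(W)$, choose a compact open $\widetilde{D}\subset W\setminus\{0\}$
consisting of one $\bigO_\p^\times$-orbit on each line in $D$, and put
$\mu(D)=\xi(1_{\widetilde{D}})$. This does not depend on the choice, and it
defines an equivariant $\cH(G')$-valued measure on $\PP(W)$. Its total mass is
$\xi(L)-\xi(\varpi L)=0$.

If all of these measures vanished, then $\xi$ would not depend on $L_\p$. Its
values would be invariant under $G'(F_\p)$, and so constant, by strong
approximation. This contradicts Lemma \ref{constants}.

Let $\mathcal{M}(\Z)$ and $\mathcal{M}(\F_l)=\mathcal{M}(\Z)/l$ be the groups of
finitely additive measures of total mass zero on $\PP(W)$. By strong
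approximation, $\cH(G')^K$ is the space of locally constant functions on
$\Gamma_K\backslash\SL(W)$. Evaluating at the identity, we therefore obtain a
non-zero harmonic system of type $(S\setminus\{\p\},\nu)$ in
$\varinjlim_K\mathcal{M}(\F_l)^{\Gamma_K}$. This is a smooth representation of
$G(\A^\p)$, on which the dense subgroup $G'(F)$ acts in the natural way. The
pro-order of $G(F_\p)$ is prime to $l$, so by \eqref{unif} it suffices to
construct a $G'(F)$-equivariant injection
\[\varinjlim_K\mathcal{M}(\F_l)^{\Gamma_K}\To
\varinjlim_KH^1(\Gamma_K\backslash\Omega,\mu_l)\simeq\cH(G)^{G(F_\p)}.\]

The group of invertible functions on $\Omega$ modulo constants, over either
$F_\p$ or $\C_p$, is equivariantly isomorphic to $\mathcal{M}(\Z)$, with $w/w'$
corresponding to $\delta_w-\delta_{w'}$ (\cite{gek20}, \cite{jun23}). Let
$\mathcal{U}\subset\bigO(\Omega_{\C_p})^\times$ be generated by
$\bigO(\Omega_{F_\p})^\times$ and a compatible system of $l$-power roots of
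$\varpi$. The constants in $\mathcal{U}$ form the group
$\bigO_\p^\times\times\varpi^{\Z[1/l]}$, which is uniquely $l$-divisible. So
$\mathcal{U}$ has no $l$-torsion, and
\[\mathcal{U}/\mathcal{U}^l=\mathcal{M}(\F_l)=
\bigO(\Omega_{\C_p})^\times/\bigO(\Omega_{\C_p})^{\times l}.\]
If $u\in\mathcal{U}$ represents a $\Gamma_K$-invariant measure, then for each
$\gamma\in\Gamma_K$ there is a unique $c_\gamma\in\mathcal{U}$ with
$\gamma^*u=c_\gamma^lu$. By uniqueness $c_\gamma$ is a cocycle, so $\Gamma_K$
acts on the cover $y^l=u$ by $\gamma^*y=c_\gamma y$. The quotient is a
$\mu_l$-torsor on $\Gamma_K\backslash\Omega$, which is algebraic by rigid GAGA.
Its class depends only on the measure, and is additive and compatible with
restriction and with $G'(F)$. If the measure is non-zero then the torsor is
non-trivial on $\Omega$, and so its class is non-zero in the direct limit.
\end{proof}

These results are enough to prove Theorem \ref{systems} when $B$ ramifies above
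a single place of $F$. In general we must also pass from hyperbolic groups to
definite groups, and for this we need integral models.

Let $G$ be hyperbolic and of Drinfeld type, and let $\p$ now be a split place,
oriented by $W$. Put $T=W^\vee$, and let $\gP|\p$ be the place for which $T$ is
a $B_\gP$-module. Let $R$ be the ring of integers in an algebraic closure of
the completed maximal unramified extension $\breve{F}_\p$ of $F_\p$. Identify
$R[1/p]$ with $\C$ in such a way that $F\to F_\p\to\C$ is $\tau$.

For a lattice $\Lambda\subset T$, let $X_\Lambda$ be the tower of varieties
$X_{\SL(\Lambda)K}$, for small $K\subset G(\A^\p)$. Geometric statements about
towers refer to a cofinal set of levels, and their cohomology is the direct
limit. The action of $\SL(T)$ canonically identifies the towers attached to
lattices of the same volume. Let $Y$ be the disjoint union of these towers, one
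for each volume. Define $Y_1$ in the same way, using pairs
$\Lambda\subset\Lambda'$ of index $q$. There are maps $a,b:Y_1\to Y$ which
remember $\Lambda$ and $\Lambda'$ respectively, and an automorphism $s$ of $Y$
given by $\Lambda\mapsto\varpi^{-1}\Lambda$. Note that
$H^1(X_\Lambda)=\cH(G)^{\SL(\Lambda)}$.

\begin{lemma}\label{models}
These towers have the following properties.
\begin{itemize}
\item[M1.] $Y$ has a smooth model $\cY$ over $R$, with finite \'etale
transition maps, to which $s$ and the action of $G(\A^\p)$ extend. It carries a
one-dimensional divisible $\bigO_\p$-module $\cG$ of height $n$, with Tate
module $\Lambda$, which is a universal deformation at each closed point of the
special fibre $\overline{Y}$. The categories of $\F_l$-torsors on $Y$, $\cY$
and $\overline{Y}$ are equivalent.
\item[M2.] The scheme $\cY_1$ of $\bigO_\p$-submodules of order $q$ in
$\cG[\varpi]$ is a normal model of $Y_1$. The map $a:\cY_1\to\cY$ is finite,
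and $b$ extends to $\cY_1$, with $b^*\cG$ the quotient of $a^*\cG$ by the
submodule.
\item[M3.] The locus $Z\subset\overline{Y}$ on which the formal part of $\cG$
has height at least $n-1$ is a smooth curve. The restriction maps
$H^1(\cY)\to H^1(Z)$ and $H^1(\cY_1)\to H^1(a^{-1}Z)$ are injective.
\item[M4.] Let $x$ be a supersingular point of the tower $\overline{Y}$, that
is, one at which $\cG$ is formal. There is a definite group $G'=\SU(B',*)$, with
$B'_\gP$ of invariant $1/n$, and an isomorphism
$B'\otimes\A^\p\simeq B\otimes\A^\p$ of $E\otimes\A^\p$-algebras with
involution, such that $G'(F)\subset G(\A^\p)$ fixes $x$.
\end{itemize}
\end{lemma}

\begin{proof}
These are familiar properties of the models of \cite{ht01} and \cite{ty07}. We
give the argument because we assume nothing about the other places above $p$,
or about the level at those places.

Regard $B$ as a right module over itself. Choose a positive involution of $B$,
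and a $\Q$-valued skew-Hermitian form on this module which induces $*$ on the
left multiplications. This is a PEL datum with special unitary group $G$. By
scaling the form by an element of $F^\times$, we arrange that among the
embeddings $E\to\C$ inducing $\gP$, only the one above $\tau$ occurs in the Lie
algebra, and that it has multiplicity $n$. (This fixes the complex structure on
$\ball$, which has no effect on $\cH(G)$.) Choose an order in $B$ which is
maximal at $\p$, and a stable lattice which is self-dual at $\p$ and equal to
$\Lambda^n$ at $\gP$. For a cofinal set of $K$, the variety
$X=X_{\SL(\Lambda)K}$ is a component of the resulting fine moduli space over
$\C$. Let $\cX$ be the normalisation in $X$ of the Siegel moduli scheme over
$R$, with a level structure prime to $p$. The endomorphisms of the universal
abelian scheme $A$ extend to $\cX$, and $A[\gP^\infty]=\cG^n$ with $\cG$
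one-dimensional of height $n$. Write $A'$ for the product of the $A[v^\infty]$
over the places $v|p$ of $F$ other than $\p$.

Let $x$ be a closed point of the special fibre, and lift it to
$\widetilde{x}\in\cX(R)$. Form the normalisation over the ring of integers $O$
of a large finite extension of $\breve{F}_\p$, and let $N$ be its completed
local ring at the image of $x$. This is a domain of dimension $n$. The
universal deformation ring of $\cG_x$ over $O$ is
$D=O[[t_1,\dots,t_{n-1}]]$ (\cite{dri74}), and $\cG$ gives a map $D\to N$. By
the Serre--Tate theorem, we can deform $A_x$ over $D$, with its polarisation
and endomorphisms, by taking the universal deformation of $\cG_x$ and the
constant deformation $A'_{\widetilde{x}}$ of $A'_x$. The level structure at
$\widetilde{x}$ extends over $D[1/p]$. Since $D$ is a normal domain, this gives
a map $N\to D$, and the composite $D\to N\to D$ is the identity. Comparing
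dimensions, $N=D$. By quasi-compactness one $O$ serves for all $x$.

So $\cX$ is smooth, the transition maps are \'etale, and $A'$ is constant on
formal neighbourhoods. The last property shows that the quasi-isogenies
defining the action of $G(\A^\p)$ extend to the models, as does the one
defining $s$. The corresponding maps then extend by normality.

Since $B$ is a division algebra or a matrix algebra, $A$ cannot degenerate
unless $F=\Q$ and $B=M_n(E)$, and outside this case $\cX$ is projective. In
this case $\cX$ is a component of the usual model at hyperspecial level, and it
has a smooth toroidal compactification and a projective minimal
compactification (\cite{lan13}). In either case the special fibre of $\cX$ is
connected and the last assertion of M1 holds, as $l\neq p$.

For M2, consider a point of $\cY_1$ in characteristic $p$. If the submodule is
\'etale there, then the deformation ring is a power series ring over $O$, by
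Drinfeld's description of extensions of an \'etale module by a formal one. If it
is connected, choose a coordinate $z$ on the formal part for which
$\F_q^\times$ acts linearly. Then $[\varpi](z)=z\,g(z^{q-1})$, where
$g(y)=\varpi+ty+\cdots$ and $t$ is a unit or one of the parameters $t_i$. The
connected submodules are the subschemes $z^q=yz$ with $g(y)=0$. So the completed
local ring is $D[[y]]/(g(y))$, and $\cY_1$ is a base change of a semistable
scheme. Hence it is normal. Modifying $A$ by the submodule at $\gP$, and dually
at $\overline{\gP}$, gives a map to the Siegel scheme, which lifts to $\cY$ by
normality.

For M3, the smoothness of $Z$ follows from M1. The loci on which the formal
part has height at least $2,\dots,n-1$ are cut out successively by Hasse
invariants, which are sections of positive powers of the cotangent line
$\omega_\cG$. Let $\cX^*$ be $\cX$ or its minimal compactification, so that the
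Hodge line bundle $\omega_A$ is ample on $\cX^*$. The group of
$\SU(n-1,1)$-equivariant line bundles on $\ball$ is cyclic, so $\omega_A$ and
$\omega_\cG$ have a common positive power on $X$. The same holds on $\cX$,
which is smooth with connected special fibre. If there is a boundary then it is
ordinary, as $p$ splits in $E$, and we use the Hasse invariant of $A$ for the
first step. By Serre vanishing, powers of these Hasse invariants lift to $n-2$
sections of a very ample bundle on $\cX^*$. The special fibre of their common
zero locus $\cZ$ is supported on $Z\cap\cX$, so $\cZ$ is proper over $R$ and
contained in $\cX$.

As $\dim X=n-1$, the preimage of $\cZ_\C$ in any connected finite \'etale cover
of $X$ is non-empty and connected. This is Theorem 3.3.3 of \cite{laz04},
applied to the normalisation of $\cX^*_\C$ in the cover. Now an $\F_l$-torsor
on $\cY_1$ which is trivial on $a^{-1}Z$ is trivial on $a^{-1}\cZ$, by proper
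base change. It is therefore trivial on the generic fibre, and so on the normal
scheme $\cY_1$. The same argument applies to $\cY$.

For M4, lift $x$ to an $R$-point $\widetilde{x}$ of the tower, and let $B'$ be
the commutant of our order in $\End^0(A_x)$, with its Rosati involution. The
Hodge filtration of $A'_{\widetilde{x}}$ is a sum of eigenspaces for $E$. Hence
$A_x[w^\infty]$ is isoclinic for each place $w|p$ of $E$ not above $\p$, and it
is so above $\p$ by assumption. Thus $A_x$ is basic, a power of its Frobenius
lies in $E$, and by Tate's theorems the completions of $B'$ are the commutants
in the rational Tate and Dieudonn\'e modules (6.28 and 6.29 of \cite{rz96}). In
particular $B'_\gP=\End^0(\cG_x)$ has invariant $1/n$. At the places $v|p$
other than $\p$, the algebra $B'_v$ preserves the Hodge filtration, so it acts
on $A'_{\widetilde{x}}$ up to isogeny. The Tate modules of $A_{\widetilde{x}}$
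now give the required isomorphism $B'\otimes\A^\p\simeq B\otimes\A^\p$.

An element $\gamma\in G'(F)$ acts on $\cG_x$ as an automorphism. Twisting the
deformation $\cG_{\widetilde{x}}$ by it, while keeping $A'_{\widetilde{x}}$ and
the level structure, gives a second lift $\widetilde{x}'$ of $x$. Then $\gamma$
lifts to a quasi-isogeny $A_{\widetilde{x}}\to A_{\widetilde{x}'}$ which is an
isomorphism at $\p$. So the two lifts differ by the action of
$\gamma\in G(\A^\p)$, and $\gamma$ fixes $x$.
\end{proof}

The kernel of the $q$-power Frobenius of $\cG$ gives a section of $a$ over
$\overline{Y}$. Let $\Fr:\overline{Y}\to\overline{Y}$ be its composite with
$b$. Over a non-supersingular geometric point of $Z$ there is exactly one other
submodule of order $q$, and it is \'etale. We replace $Z$ and $a^{-1}Z$ by
their perfections, which does not change their \'etale covers. Then $a^{-1}Z$
is the union of two sections over $Z$, which meet exactly over the
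supersingular points. On the first, $b$ is $\Fr$. Let $V:Z\to Z$ be the map
given by $b$ on the second.

Lift a non-supersingular point of $Z$ to $R$. The points of
$\cG[\varpi]=\varpi^{-1}\Lambda/\Lambda$ which lie in the formal part form a
hyperplane $H$. Dividing in two ways by a plane not contained in $H$, and
dividing along a complete flag whose first line is not in $H$, shows that on
$Z$ we have
\begin{equation}\label{FV}
\Fr V=V\Fr,\qquad\Fr^{n-1}V=s.
\end{equation}
Put $\Phi=s^{-1}\Fr^n$. It preserves each component of $\overline{Y}$ and
commutes with $G(\A^\p)$. By \eqref{FV} it fixes every supersingular point.

Let $\xi$ be a harmonic system of type $(\{\p\},\nu)$ in $\cH(G)$. The classes
$\xi(\Lambda^\vee)\in H^1(X_\Lambda)$ together give a class in
$H^1(Y)=H^1(\cY)=H^1(\overline{Y})$, which we also call $\xi$. By (H2) we have
$s^*\xi=\nu^{-1}\xi$.

\begin{lemma}\label{frob}
If $\nu\neq q^n$, then $\Fr^*\xi=\xi$, and so $\Phi^*\xi=\nu\xi$.
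\end{lemma}

\begin{proof}
Let $\cX(\varpi)$ be the normalisation of the model of $X_\Lambda$ in the cover
of principal level $\varpi$, which has group $\SL_n(\F_q)$. By M2 and
normality, each subspace $J\subset\varpi^{-1}\Lambda/\Lambda$ gives a map
$b_J:\cX(\varpi)\to\cY$, corresponding to division by $J$. Duality reverses
inclusions, so (H1) says that for each plane $P$ we have
\[\sum_{0\subsetneq J\subsetneq P}b_J^*\xi=b_0^*\xi+q\,b_P^*\xi.\]
This holds on the generic fibre, and hence on the normal scheme $\cX(\varpi)$.

Let $Z'\subset\cX(\varpi)$ be an irreducible curve above a component of $Z$.
Its degree over this smooth curve is prime to $l$, so pullback to $Z'$ is
injective on $H^1$. The sections of $\cG[\varpi]$ which vanish on $Z'$ form a
hyperplane $H$, of dimension $n-1\geq2$. Taking first $P\subset H$ and then
$P\not\subset H$, we find that in $H^1(Z)$
\[(q+1)\Fr^*\xi=\xi+q(\Fr^*)^2\xi,\qquad
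\Fr^*\xi+qV^*\xi=\xi+qV^*\Fr^*\xi.\]
Put $\delta=\Fr^*\xi-\xi\in H^1(Z)$. These relations say that
$\Fr^*\delta=V^*\delta=q^{-1}\delta$, so $s^*\delta=q^{-n}\delta$ by
\eqref{FV}. But $s^*\delta=\nu^{-1}\delta$, so $\delta=0$, and the result
follows from M3.
\end{proof}

The next result plays the role of Ihara's lemma.

\begin{lemma}\label{ihara}
Let $G$ be hyperbolic and of Drinfeld type, let $\p\neq\rr$ be split places,
and let $\nu_\rr$ be generic. Then every harmonic system $\xi$ of type
$(\{\rr\},\nu_\rr)$ in $\cH(G)^{G(F_\p)}$ is zero.
\end{lemma}

\begin{proof}
We use the models at $\rr$, rather than those at $\p$. Suppose that
$\xi(\Lambda^\vee)\neq0$, and let $\cT$ be a torsor with this class on the
special fibre of the tower $X_\Lambda$. By Lemma \ref{frob}, the difference
$\cT'=\Phi^*\cT-\cT$ has class $(\nu_\rr-1)\xi(\Lambda^\vee)\neq0$.

Choose a compact open subgroup $K$ away from $\p$ and $\rr$ which fixes the
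class of $\cT$. For $g\in KG(F_\p)$ there is an isomorphism $g^*\cT\simeq\cT$,
unique up to a constant. The isomorphism $g^*\cT'\simeq\cT'$ that it induces
does not depend on the constant, so $KG(F_\p)$ acts on $\cT'$. A small open
subgroup acts through the descent of $\cT'$ to finite level. If $g$ fixes a
supersingular point $x$, then it acts trivially on $\cT'_x=\cT_x-\cT_x$.

By M1, the torsor $\cT'$ and the action lift to characteristic zero. Pulling
back to $\ball$ gives a homomorphism
\[\zeta:\Gamma=G(F)\cap\SL(\Lambda)KG(F_\p)\To\F_l,\]
whose restriction to a small congruence subgroup represents the class of
$\cT'$. So $\zeta\neq0$. By strong approximation, $\Gamma$ is dense in
$G(F_\tau)\times\SL(\Lambda)$. This group has no continuous quotient of order
$l$, so each coset of $\ker\zeta$ is dense in it as well. We can therefore find
$\gamma\in\Gamma$ with $\zeta(\gamma)\neq0$ which is regular elliptic at $\tau$
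and has irreducible characteristic polynomial over $F_\rr$.

Let $z\in\ball$ be the fixed point of $\gamma$. The field $E(\gamma)$ has
degree $n$ over $E$ and acts on $A_z$ up to isogeny. So $A_z$ has complex
multiplication, and $z$ extends to an $R$-point of the tower. Its reduction $x$
is fixed by $\gamma$. A field of degree $n$ over $F_\rr$ acts on $\cG_x$ up to
isogeny, so $\cG_x$ is isoclinic and $x$ is supersingular. Thus $\gamma$ acts
trivially on $\cT'_z=\cT'_x$, which contradicts $\zeta(\gamma)\neq0$.
\end{proof}

\begin{thm}\label{down}
Let $G$ be hyperbolic and of Drinfeld type. Suppose that $\cH(G)$ contains a
non-zero harmonic system of type $(S,\nu)$, where $\nu_\p=1$ for some
$\p\in S$ and $\nu_\rr$ is generic for some $\rr\in S$. Then for a definite
group $G'$ as in {\rm M4}, the space $\cH(G')$ contains a non-zero harmonic
system of type $(S\setminus\{\p\},\nu)$.
\end{thm}

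\begin{proof}
We use the models at $\p$. Let $\xi$ be the given system, and choose $\Lambda$
so that the system $\xi_0=\xi(\Lambda^\vee,\,\cdot\,)$ in the remaining
variables is non-zero. By Lemma \ref{frob}, its values lie in
$H^1(X_\Lambda)^\Phi$.

Let $\Xi$ be the profinite set of supersingular points of the tower
$X_\Lambda$. Given a torsor $\cT$ on the special fibre whose class is fixed by
$\Phi$, choose an isomorphism $\Phi^*\cT\simeq\cT$. At $x\in\Xi$ this is an
automorphism of $\cT_x$, that is, an element $f(x)\in\F_l$. Changing the
isomorphism adds a constant to $f$. So we have a $G(\A^\p)$-equivariant linear
map
\[H^1(X_\Lambda)^\Phi\To C^\infty(\Xi,\F_l)/\F_l.\]
We claim that it does not kill $\xi_0$.

Fix the lattices away from $\p$, and let $\cT$ be a torsor on all of
$\overline{Y}$ with class $\xi$. By Lemma \ref{frob} there are isomorphisms
$\alpha:\Fr^*\cT\to\cT$ and $\beta:s^*\cT\to\cT$. We may compute $f$ using the
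isomorphism $\alpha^n\beta^{-1}:\Phi^*\cT\to\cT$, where $\alpha^n$ denotes the
$n$-fold iterate. On the first section of $a^{-1}Z$, the map $\alpha$ is an
isomorphism $b^*\cT\simeq a^*\cT$. On the second, \eqref{FV} gives the
isomorphism
\[b^*\cT=V^*\cT\xrightarrow{\ (\alpha^{n-1})^{-1}\ }
(\Fr^{n-1}V)^*\cT=s^*\cT\xrightarrow{\ \beta\ }\cT=a^*\cT.\]
Over a point $x\in\Xi$, these two isomorphisms differ by $f(x)$. So if $f$ is
constant, we can adjust one of them by this constant and glue them over the
component indexed by $\Lambda$. By M3, $a^*\xi=b^*\xi$ on that component of
$Y_1$. This means that $\xi(\Lambda^\vee)=\xi(\Lambda'^\vee)$ for
$\Lambda'\supset\Lambda$ of index $q$. The groups $\SL(\Lambda)$ and
$\SL(\Lambda')$ generate $G(F_\p)$, so $\xi(\Lambda^\vee)$ is fixed by
$G(F_\p)$. If this happened for every choice of the other lattices, then
$\xi_0$ would vanish by Lemma \ref{ihara}. This proves the claim.

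By Lemma \ref{constants}, the image of $\xi_0$ lifts to a non-zero harmonic
system in $C^\infty(\Xi,\F_l)$. Choose $x\in\Xi$ at which one of its values does
not vanish, and restrict to the $G(\A^\p)$-orbit of $x$. By M4 this gives a
non-zero harmonic system in the space of locally constant functions on
$G'(F)\backslash G'(\A^\p)$, which is a subspace of $\cH(G')$.
\end{proof}

It remains to combine the two transfers.

\begin{proof}[Proof of Theorem \ref{systems}]
Let $\p_1,\dots,\p_m$ be the places of $F$ above which $B$ ramifies. Put
$G_m=G$, and for $j=m,\dots,1$ let $G_{j-1}$ be the inner form obtained from
$G_j$ by making $\p_j$ split and interchanging $\SU(n)$ and $\SU(n-1,1)$ at
$\tau$. These groups exist, by section 2 of \cite{clo91}: there is no
obstruction when $n$ is odd, and when $n$ is even there is a single parity
condition, which is reversed by each of the two local changes. By the Hasse
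principle, the corresponding algebras with involution are determined by their
completions. The $G_j$ are of Drinfeld type, they are alternately hyperbolic
and definite, and $G_0$ comes from a matrix algebra.

We orient $\p_j$ for $G_{j-1}$ as follows. If $G_j$ is hyperbolic, we take the
orientation given by \eqref{unif}. If $G_j$ is definite, we take the
orientation for which $\gP$ is the place above $\p_j$ where the algebra of
$G_j$ has invariant $1/n$; the group $G'$ of M4 is then $G_j$. We carry these
orientations, and the given orientation of $\rr$, to $G_0$ by the local
identifications. None of these choices depends on $l$.

By Lemma \ref{theta}, for all but finitely many $l$ there is a non-zero
harmonic system in $\cH(G_0)$ on the set $\{\p_1,\dots,\p_m,\rr\}$, with every
$\nu_{\p_j}=1$ and with the given value of $\nu_\rr$. Applying Theorems
\ref{up} and \ref{down} alternately, we obtain for each $j$ a non-zero harmonic
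system in $\cH(G_j)$ on $\{\p_{j+1},\dots,\p_m,\rr\}$. The case $j=m$ is the
theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix an oriented split place $\rr$. For $l\geq5$ there is a generic
$\nu_\rr\in\F_l^\times$, so for all but finitely many $l$ Theorem
\ref{systems} gives a non-zero harmonic system of type $(\{\rr\},\nu_\rr)$ in
$\cH(G)=\Hom_\cts(C(G),\F_l)$. By Lemma \ref{constants}, the group
$\SL_n(F_\rr)$ acts non-trivially on this space. Since the action is smooth,
and $\SL_n(F_\rr)$ has no proper open normal subgroup, the space is
infinite-dimensional.
\end{proof}

\end{document}
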